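# Resolution of nonsingularities and fields of moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a hyperbolic curve over an arbitrary complete algebraically closed extension $C$ of $\mathbf Q_p$. We determine which points of its Berkovich space lie under components of the stable reductions of its finite étale covers. They are the points of type 2 defined over the completed algebraic closure of the field of moduli of $X$. This answers Tamagawa's problem on resolution of nonsingularities in mixed characteristic, for every residue field, and proves resolution of nonsingularities for every hyperbolic curve over $\mathbf C_p$.

## 1 Introduction

Let $p$ be a prime, $C$ a complete algebraically closed extension of $\mathbf Q_p$, and $X$ a hyperbolic curve over $C$. A finite étale cover $Y\to X$ extends to a morphism $\mathcal Y\to\mathcal X$ of stable marked models. Because of wild ramification this morphism need not be finite, and $\mathcal Y$ may be singular above a smooth point of $\mathcal X$. Tamagawa [Ta] asked whether this can be arranged above a prescribed closed point, and called the phenomenon *resolution of nonsingularities*.

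Lepage formulated a stronger property [Le1, Def. 2.1], [Le2, §1]. Call a point $x\in X^{\rm an}$ of type 2 *resolvable* if it lies under a vertex of the stable marked model of some finite étale cover. The property is:

$({\rm RNS})$ every point of type 2 of $X^{\rm an}$ is resolvable.

The general existence results known to us are the following.

- Tamagawa solved his problem over discrete valuation rings of mixed characteristic whose residue field is algebraic over $\mathbf F_p$ [Ta, Thm. 0.2(v)].
- Lepage proved (RNS) over $\mathbf C_p$ for hyperbolic open subsets of Mumford curves defined over $\overline{\mathbf Q}_p$, and for curves of quasi-Belyi type [Le1].
- Mochizuki and Tsujimura proved it for all hyperbolic curves over finite extensions of $\mathbf Q_p$ [MT, Thm. A].

The last theorem is the geometric input both of the absolute $p$-adic Grothendieck conjecture [MT] and of the covering theorem [OA1] which accompanies the proof of the $p$-adic section conjecture [OA2].

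These results do not reach a general proper curve over $\mathbf C_p$, or residue fields transcendental over $\mathbf F_p$. In the latter case some condition is needed, since enlarging $C$ creates new points but no new covers. We show that this is the only obstruction.

Let $C_X\subset C$ be the smallest complete algebraically closed subfield over which $X$ is defined, and write $X=X_0\otimes_{C_X}C$ (see 2.3). Fix a set $\Sigma$ of primes containing $p$ and at least one other prime $\ell$. A *$\Sigma$-cover* is a connected finite étale Galois cover whose degree has all its prime factors in $\Sigma$.

**1.1 Theorem.** *For a point $x\in X^{\rm an}$ of type 2 the following are equivalent:*

*i) $x$ is resolvable;*

*ii) some $\Sigma$-cover of $X$ has a point of positive genus above $x$;*

*iii) $x$ is defined over $C_X$.*

*Consequently $X$ satisfies* (RNS) *if and only if $C_X=C$. In particular every hyperbolic curve over $\mathbf C_p$ satisfies* (RNS).

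The stable model descends to $C_X$, so its special fibre is defined over the residue field of $C_X$.

**1.2 Corollary.** *Let $z$ be a smooth unmarked closed point of the special fibre of $\mathcal X$. There is a finite étale cover whose stable model has a node above $z$ if and only if $z$ is rational over the residue field of $C_X$.*

If $X$ comes from a discretely valued field $K$ and $C=\widehat{\overline K}$, all covers descend to finite extensions of $K$. So the corollary answers Tamagawa's problem over every discrete valuation ring of mixed characteristic.

The answer cannot be read off from a finite truncation of the model. Suppose that $u\in\mathcal O_C$ has transcendental residue $\bar u$, and let $\lambda_0\in\overline{\mathbf Z}_p$ have residue different from $0,1$. On $\mathbf P^1\setminus\{0,1,\infty,\lambda\}$, the point $\bar u$ lies under a node of some cover when $\lambda=\lambda_0+p^Nu$, for any $N\ge1$. It does not when $\lambda=\lambda_0$.

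I) *Local results.* In §2 we attach to $X$ a closed set $\Lambda(X)$ of classical points. It consists of the cusps and of the *virtual cusps*, near which there are arbitrarily small discs covered by components with several ends. In §3 we show that every zero of the Hodge–Tate form of a $\mathbf Z_p(1)$-torsor lies in $\Lambda(X)$, provided the form is nonzero.

II) *Global results.* In §4 we prove that puncturing $X$ at virtual cusps produces nothing new: over any affinoid, a cover of the punctured curve is dominated by a cover of $X$. Thus §3 can be applied repeatedly. On the projective line this forces $\Lambda(X)\setminus\{\infty\}$ to be an algebraically closed field (§5). On a proper curve, ratios of Hodge–Tate forms lead to a differential algebra of functions whose critical points all lie in $\Lambda(X)$. A Wronskian extracts the moduli of $X$ from this algebra (§6). The main results are deduced in §7.

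The link between zeros of Hodge–Tate forms and stable reduction is due to Lepage ([Le1, Prop. 2.4], [Le2, §1]), for zeros whose order is not of the form $p^k-1$. We remove that restriction by a different argument. Cyclic covers of components of the special fibre, as in 3.3, appear in [MT] and [OA1]. The closest precedent for §4 is [OA1], where cycles above discs and covers of graphs are used to construct a cover with a prescribed exterior sheet. The use of logarithmic derivatives in §5 goes back to Belyi [Be]. We do not use any earlier case of (RNS). Equal characteristic and the case $\Sigma=\{p\}$ are not treated.

**Contents.**

1. Introduction.
2. Preliminaries.
3. Kummer towers and Hodge–Tate forms.
4. Filling in virtual cusps.
5. The projective line.
6. Proper curves.
7. The resolvable points.
8. Appendix: Kummer classes of cycles.

# I. Local Theory

## 2 Preliminaries

**2.1** *Curves and covers.* A *curve* is a smooth connected algebraic curve $X$ over $C$. Its smooth compactification is $\overline X$, and the points of $\overline X\setminus X$ are its *cusps*.

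Every component of the pull-back of a $\Sigma$-cover is a $\Sigma$-cover. Finitely many $\Sigma$-covers of $X$ are dominated by a single one, and so is a $\Sigma$-cover of a $\Sigma$-cover. We use these facts without comment.

**2.2** *Analytic curves.* We work with Berkovich spaces and use GAGA and the structure theory of curves; see [Ber], [BPR], [ABBR]. Affinoids are strict, and radii belong to $|C^\times|$. The *genus* of a point of type 2 is the genus of its residue curve. By Lüroth's theorem, a point lying above a point of positive genus has positive genus.

A *branch* at a point of type 2 is a tangent direction. It is represented by thin open annuli. Under a finite morphism, the preimage of a sufficiently thin such annulus is a disjoint union of open annuli, which represent the branches above the given one.

Let $W$ be a connected affinoid domain in a curve. We write $v(W)$ for the number of branches leaving $W$. Equivalently, $v(W)$ is the number of points at infinity of the normalization of the canonical reduction of $W$. A finite surjective morphism $W\to W'$ induces a finite surjective morphism of reductions [BGR, §6.3], so that
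$$v(W)\ge v(W').\tag{2.2.1}$$

A unit on an annulus with coordinate $T$ has the form $cT^n(1+h)$, where $|h|<1$ and $h$ has no constant term. We call $n$ its *order*. It is the slope of the logarithm of the absolute value as a function of $\log|T|$. The norm along a finite morphism of compatibly oriented annuli preserves orders: if the degree is $d$, both logarithms are multiplied by $d$.

**2.3** *The field $C_X$.* A hyperbolic curve $X$ defines a point of the coarse moduli scheme over $\mathbf Q$ of curves with unordered marked points. The residue field of this point is the field of moduli of $X$. Let $C_X$ be the closure in $C$ of its algebraic closure. It is the smallest complete algebraically closed field of definition of $X$, and it contains $\mathbf C_p$. The model $X_0$ over $C_X$ is unique, because the schemes of isomorphisms between hyperbolic curves are finite. Every finite étale cover of $X$ descends to $X_0$ [SGA1, XIII, 4.6].

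A point $x_0\in X_0^{\rm an}$ of type 2 is a vertex of some semistable model. The corresponding vertex of the base change of this model is a point $\iota(x_0)\in X^{\rm an}$ above $x_0$, independent of the model. The map $\iota$ preserves the genus and commutes with finite morphisms. The points in its image are said to be *defined over $C_X$*.

**2.4 Definition.** *A closed disc $D\subset X^{\rm an}$ is* branching *for $X$ if there is a $\Sigma$-cover of $X$ in which the components $W$ above $D$ satisfy $v(W)\ge2$. A point $a\in X(C)$ is a* virtual cusp *if every neighbourhood of $a$ contains a branching disc. We denote by $\Lambda(X)\subset\overline X(C)$ the set of cusps and virtual cusps.*

The branching discs are not required to contain $a$. It follows that $\Lambda(X)$ is closed.

**2.5 Lemma.** *Let $\psi\colon\overline X\to\overline{X'}$ be a nonconstant morphism with $\psi(X)\subset X'$. Then $\psi^{-1}(\Lambda(X'))\subset\Lambda(X)$.*

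*Proof:* Let $a\in X(C)$ map to a virtual cusp. On arbitrarily small discs $B\ni a$ and $B'\ni\psi(a)$, and in suitable coordinates, $\psi$ is the map $z\mapsto z^m$. Let $D'\subset B'$ be a branching disc, with associated cover $Y'$. A component $D$ of $\psi^{-1}(D')$ in $B$ is a closed disc. Let $Y$ be a component of $X\times_{X'}Y'$. Each component of $Y$ above $D$ is finite and surjective over a component of $Y'$ above $D'$. By (2.2.1), $D$ is branching. ∎

## 3 Kummer towers and Hodge–Tate forms

**3.1** *The Hodge–Tate map.* For a smooth analytic curve $V$ over $C$ there is an additive map
$$\mathrm H^1(V,\mathbf Z_p(1))\longrightarrow \mathrm H^0(V,\Omega^1),\qquad c\longmapsto\omega_c .$$
It commutes with restriction to open subspaces and sends the Kummer class of a unit $u$ to $du/u$ [Sch, Prop. 3.23 and Lemma 3.24].

If $V$ is proper, the forms $\omega_c$ span $\mathrm H^0(V,\Omega^1)$ over $C$. Indeed, the $C$-linear extension of the map is an edge map of the Hodge–Tate spectral sequence [Sch, Thm. 3.20], and its cokernel embeds in $\mathrm H^2(V,\mathcal O)=0$.

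**3.2 Theorem.** *Let $X$ be a curve and let $c\in\mathrm H^1(X,\mathbf Z_p(1))$ satisfy $\omega_c\ne0$. Then every zero of $\omega_c$ in $X$ is a virtual cusp.*

We first give a criterion for a disc to be branching.

**3.3 Lemma.** *Let $D\subset X^{\rm an}$ be a closed disc. Suppose that some $\Sigma$-cover $Y\to X$ has a component $W$ above $D$ which is not a closed disc. Then $D$ is branching.*

*Proof:* We may assume $v(W)=1$. Enlarge $W$ by a thin annulus along its outgoing branch, and glue in an open disc along this annulus. If $W$ contained neither a loop nor a point of positive genus, the resulting proper curve would have genus zero. Then $W$ would be the complement of an open disc in $\mathbf P^1$, contrary to the hypothesis.

Choose a semistable model of $\overline Y$ having the boundary of $W$ among its vertices. If $W$ contains a point of positive genus, take an étale $\mathbf Z/\ell$-torsor on the special fibre which is nontrivial on the corresponding normalized component. Otherwise take one coming from the dual graph and nontrivial on a loop of $W$. Lift it to the model, which is possible since $\mathcal O_C$ is henselian.

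The preimage $W'$ of $W$ in the generic fibre is connected. As the cover of models is étale, the outgoing branch of $W$ has $\ell$ preimages, so $v(W')=\ell$. Now dominate the cover by a $\Sigma$-cover of $X$ and apply (2.2.1). ∎

**3.4** *Proof of Theorem 3.2.* Let $a$ be a zero of $\omega_c$. Choose a small closed disc $\{|T|\le1\}$ centred at $a$.

As in [Le2, §1], we first represent $c$ by a unit. Modulo $p^n$ it is the class of a unit $u_n$ with $u_n(0)=1$, and $u_{n+1}=u_nb_n^{p^n}$ for a unit $b_n$ with $b_n(0)=1$. On $D=\{|T|\le|p|\}$ we have $|b_n-1|\le|p|$. Hence the $u_n$ converge on $D$ to a unit $u$, and
$$u=u_n\Bigl(\prod_{m\ge n}b_m^{p^{m-n}}\Bigr)^{p^n}.$$
Thus $c|_D$ is the class of $u$, and $\omega_c=du/u$ on $D$.

Rescale $T$ so that $D$ is the unit disc. Then $u$ is nonconstant, $u(0)=1$ and $u'(0)=0$, so that $|u-1|\le|T|^2$. As $D$ can be taken arbitrarily small, it suffices to show that it is branching.

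Suppose that it is not. By 3.3, for every $n$ the component $W_n$ of $\{w^{p^n}=u\}$ through $(T,w)=(0,1)$ is a closed unit disc. Let $z$ be a coordinate on it. Since $W_n\to D$ is étale, $dT/dz$ is a unit, and so has constant absolute value $\kappa_n$. We bound $\kappa_n$ in two ways.

The binomial series for $u^{1/p^n}$ converges where $|u-1|\le|p|^{n+2}$. It gives a section of $W_n$ over $\{|T|\le|p|^{(n+2)/2}\}$. The function $z$ is bounded by $1$ on this section, so Cauchy's inequality yields
$$\kappa_n\ge|p|^{(n+2)/2}.$$
On the other hand $|w|=1$ on $W_n$, so $|dw/dz|\le1$. From $p^n\,dw/w=(u'/u)\,dT$ we get
$$\kappa_n\,\|u'\|_D\le|p|^n .$$
Hence $\|u'\|_D\le|p|^{(n-2)/2}$ for every $n$. This is impossible, since $u$ is nonconstant. ∎

# II. Global Theory

## 4 Filling in virtual cusps

For a cover $Y$ of a curve and an analytic domain $U$ in that curve, we write $Y_U$ for the preimage of $U$.

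**4.1 Theorem.** *Let $a_1,\dots,a_m$, with $m\ge2$, be distinct virtual cusps of a curve $X$, and put $X^\circ=X\setminus\{a_1,\dots,a_m\}$. Let $Y^\circ\to X^\circ$ be a $\Sigma$-cover and $U\subset (X^\circ)^{\rm an}$ an affinoid domain. Then there are a $\Sigma$-cover $Y\to X$ and a $U$-morphism $Y_U\to Y^\circ_U$.*

Before proving the theorem we record the consequences needed in §5 and §6.

**4.2 Corollary.** *Assume that $\Lambda(X)$ is infinite.*

*a) For every finite set $Z\subset\Lambda(X)$ we have $\Lambda(X\setminus Z)=\Lambda(X)$.*

*b) If the zeros and poles of a nonconstant rational function $u$ lie in $\Lambda(X)$, so do the zeros of $du/u$.*

*c) Let $\psi\colon\overline X\to\overline{X'}$ be nonconstant. If the preimages of the cusps of $X'$ lie in $\Lambda(X)$, then $\psi^{-1}(\Lambda(X'))\subset\Lambda(X)$.*

*Proof:* a) By 2.5, removing points can only enlarge $\Lambda$. We may therefore enlarge $Z$ so that it contains two virtual cusps. By 4.1 and (2.2.1), a disc which is branching for $X\setminus Z$ is branching for $X$.

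b) Remove the zeros and poles of $u$, apply 3.2 to the Kummer class of $u$, and use a).

c) Remove the preimages of the cusps, apply 2.5, and use a). ∎

**4.3** *Choice of discs.* Let $G$ be the Galois group of $Y^\circ$ and $e$ its order. Choose disjoint closed discs $B_i=\{|T_i|\le1\}\subset X^{\rm an}$, centred at $a_i$ and disjoint from $U$. Take them so small that $Y^\circ$ becomes trivial over $B_i\setminus\{a_i\}$ after adjoining $T_i^{1/e}$.

Fix $\theta<1$ in $|C^\times|$ such that the series $(1+h)^{1/e}$ converges for $|h|\le\theta$. Put
$$N_i=\{\theta^2<|T_i|<\theta\}\ \subset\ M_i=\{\theta^3\le|T_i|\le1\}.$$
Finally, choose branching discs $D_i\subset\{|T_i|<\theta^3\}$.

**4.4 Proposition.** *For each $i$ there is a $\Sigma$-cover $Y\to X$ such that $T_i$ has an $e$-th root on $Y_{N_i}$.*

*Proof:* Fix $j\ne i$ and put $E=\overline X^{\rm an}\setminus(D_i\cup D_j)$. This is a connected open subset. Choose a $\Sigma$-cover $Y'\to X$ in which all components above $D_i$ and $D_j$ have $v\ge2$.

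*A graph.* Define a finite bipartite graph $\mathcal G$ as follows. Its *inner* vertices are the components above $D_i$ and $D_j$. Its *outer* vertices are the components of the preimage of $E$ in $(\overline{Y'})^{\rm an}$. Its edges are the branches leaving the inner vertices. An edge has *kind* $i$ or $j$ according to the disc below it.

Every inner vertex has degree at least two. Every outer vertex is finite and surjective over $E$, so it meets edges of both kinds.

Represent the edges by thin annuli. Retract each annulus onto its skeleton and collapse each component of the complement of the annuli to a point. This gives a continuous map $(\overline{Y'})^{\rm an}\to\mathcal G$. Finite coverings of $\mathcal G$ pull back to finite topological coverings of $(\overline{Y'})^{\rm an}$, which are finite étale and algebraic by GAGA.

Replace $Y'$ by the cover obtained in this way from the covering of $\mathcal G$ with group $\mathrm H_1(\mathcal G,\mathbf Z/\ell)$. The new graph has the same local properties. It has no multiple edges, since a cycle of length two in the old graph has nonzero class modulo $\ell$.

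*A cycle.* Walk in the graph without backtracking, changing kind at every outer vertex, and stop at the first repeated vertex. The walk contains an embedded cycle $\gamma$ of length at least four. This cycle has at least two outer vertices, and it changes kind at each of them, except possibly at the repeated one. So there is an outer vertex $F$ such that exactly one edge of kind $i$ at $F$ belongs to $\gamma$.

*A Kummer class.* Lift $\gamma$ to a cycle in a skeleton of $\overline{Y'}$ containing the skeleta of our annuli. By 8.1 there is a rational function $f$ on $\overline{Y'}$, with divisor divisible by $e$, whose order along each edge is congruent modulo $e$ to the coefficient of $\gamma$.

The morphism $F\to E$ is finite and flat. Put $g=\mathrm N_{F/E}(f)$. This is a meromorphic function on $E$ with finitely many zeros and poles, all of multiplicity divisible by $e$. By 2.2, its order along the branch leaving $D_i$ is the sum of the orders of $f$ along the edges of kind $i$ at $F$. This sum is $\pm1$ modulo $e$.

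Crossing zeros and poles changes the order by multiples of $e$. Hence on $M_i$ we can write
$$g=g_1^{\,e}\;T_i^{\pm1}(1+h),$$
with $g_1$ meromorphic, $|h|<1$, and $h$ without constant term. On $N_i$ we then have $|h|\le\theta$, so $1+h$ is an $e$-th power there.

Adjoining $f^{1/e}$ gives an étale cyclic cover of $\overline{Y'}$. Let $Y\to X$ be a $\Sigma$-cover dominating it. Every conjugate of $f$ is an $e$-th power in $C(Y)$. On each component of the preimage of $E$ in $\overline Y^{\rm an}$, the function $g$ is a product of such conjugates. So $g$ is an $e$-th power above $N_i$, and therefore so is $T_i$. ∎

**4.5** *Proof of Theorem 4.1.* Let $Y_1\to X$ be a $\Sigma$-cover satisfying 4.4 for all $i$. The $G$-torsor $Y^\circ\times_XY_1$ is trivial above each $N_i$.

Cover $\overline Y_1^{\rm an}$ by the preimages $V$ and $V'$ of
$$\overline X^{\rm an}\setminus\bigcup_i\{|T_i|\le\theta^2\}\qquad\text{and}\qquad\bigcup_i\{|T_i|<\theta\}.$$
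Their intersection is the preimage of $\bigcup_i N_i$. Over $V$ take the normalization of $\overline Y_1$ in $Y^\circ\times_XY_1$, and over $V'$ take the trivial $G$-torsor. Glue them $G$-equivariantly over $V\cap V'$.

The result is finite over $\overline Y_1^{\rm an}$, hence algebraic. Its restriction to $Y_1$ is an étale $G$-torsor $Y_2$, and over $U$ it equals $Y^\circ\times_XY_1$. Any $\Sigma$-cover $Y\to X$ dominating a component of $Y_2$ has the required property. ∎

## 5 The projective line

Let $S\subset\mathbf P^1(C)$ be a finite set containing $0,1,\infty$. We denote by $C_S$ the smallest complete algebraically closed subfield of $C$ containing $S\setminus\{\infty\}$.

**5.1 Theorem.** *We have $\mathbf P^1(C_S)\subset\Lambda(\mathbf P^1\setminus S)$.*

*Proof:* Put $X=\mathbf P^1\setminus S$ and $K=\Lambda(X)\setminus\{\infty\}$. This is a closed subset of $C$ containing $S\setminus\{\infty\}$. It suffices to show that it is an algebraically closed field.

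Theorem 3.2, applied to the units $T^m(T-1)^n$, shows that $\mathbf Q\subset K$. So 4.2 applies to $X$.

*$K$ is a field.* Let $a\ne b$ be in $K$, and let $m,n,m+n$ be nonzero integers. The logarithmic derivative of $(T-a)^m(T-b)^n$ vanishes at $(na+mb)/(m+n)$. By 4.2 b), $K$ is stable under rational affine combinations. As it contains $0$, it is a $\mathbf Q$-vector space.

For $a\in K\setminus\{0,\pm1\}$, the logarithmic derivative of $(T-a)(T-1)/T^2$ vanishes at
$$\frac{2a}{a+1}=2-\frac2{a+1}.$$
It follows that $K\setminus\{0\}$ is stable under inversion. Hua's identity
$$a^2-a=\bigl((a-1)^{-1}-a^{-1}\bigr)^{-1}$$
shows that $K$ is stable under squaring, hence under multiplication. Thus $K$ is a complete field.

*$K$ is algebraically closed.* Suppose that $P\in K[T]$ is irreducible of degree $d\ge2$. Let $R\in\mathbf Q[T]$ have degree $d$ and $d$ distinct rational roots, and put $\varphi=R/P$. By Hensel's lemma there is $\varepsilon>0$ such that, for $t\in K$ with $|t|\le\varepsilon$, the fibre $\varphi^{-1}(t)$ consists of $d$ points of $K$.

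Choose $\mu\in\mathrm{PGL}_2(K)$ mapping $S$ into $\{|t|\le\varepsilon\}$, and put $\psi=\mu^{-1}\circ\varphi$. Then $\psi^{-1}(S)\subset\Lambda(X)$. By 4.2 c) with $X'=X$,
$$\psi^{-1}(\mathbf P^1(K))\subset\mathbf P^1(K).$$
The roots of $P$ form the fibre of $\psi$ over $\mu^{-1}(\infty)\in\mathbf P^1(K)$. So they lie in $K$, a contradiction. ∎

Combining 5.1 with 4.2 c) gives:

**5.2 Corollary.** *Let $X$ be a curve with $\Lambda(X)$ infinite, and let $\psi$ be a nonconstant rational function on it. If $\psi^{-1}(S)\subset\Lambda(X)$, then $\psi^{-1}(\mathbf P^1(C_S))\subset\Lambda(X)$.*

## 6 Proper curves

In this section $X$ is a proper curve of genus at least two, and $\Lambda=\Lambda(X)$. Our aim is:

**6.1 Theorem.** *If $C_X=C$, then $\Lambda=X(C)$.*

We will construct a function $\psi$ to which 5.2 applies, with $S$ containing the coefficients of an equation of $X$.

**6.2 Definition.** *A $\mathbf Q$-subspace $L\subset C(X)$ is* admissible *if $1\in L$ and the zeros and poles of every nonzero element of $L$ lie in $\Lambda$.*

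**6.3 Lemma.** *The set $\Lambda$ is infinite, and some admissible subspace generates the field $C(X)$ over $C$.*

*Proof:* By 3.1 there are $C$-linearly independent Hodge–Tate forms $\omega_1,\omega_2$. Put $f=\omega_2/\omega_1$. For $q\in\mathbf Q$, a nonzero multiple of $\omega_2-q\omega_1$ is a Hodge–Tate form. So $f^{-1}(q)\subset\Lambda$ by 3.2, and $\Lambda$ is infinite.

The zeros and poles of $f$ lie in $\Lambda$. Let $X^\circ$ be their complement, and let $\mathcal W$ be the $\mathbf Q$-span of $df/f$ and of the forms $\omega_c$ for $c\in\mathrm H^1(X,\mathbf Z_p(1))$. Every nonzero element of $\mathcal W$ has a nonzero multiple which is a Hodge–Tate form of $X^\circ$. By 3.2 and 4.2 a), its zeros and poles lie in $\Lambda$. Hence $L=\mathcal W/\omega_1$ is admissible.

The ratios $\omega_c/\omega_1$ generate the function field of the canonical image of $X$. This is $C(X)$ unless $X$ is hyperelliptic. In that case it is the fixed field of the hyperelliptic involution, and $df/(f\omega_1)\in L$ is nonzero and anti-invariant. ∎

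**6.4 Lemma.** *Let $L$ be admissible and let $b$ be a nonconstant element of the $\mathbf Q$-algebra $\mathbf Q[L]$ generated by $L$. Then the zeros and poles of $db$ lie in $\Lambda$.*

*Proof:* This is clear for the poles. By polarization, $\mathbf Q[L]$ is spanned over $\mathbf Q$ by the powers of elements of $L$. After subtracting a constant from $b$, we may write
$$b=\sum_i b_i,\qquad b_i=q_i\varphi_i^{k_i},$$
with $q_i\in\mathbf Q^\times$, $k_i\ge1$ and $\varphi_i\in L$ nonconstant.

The fibres of $\varphi_i$ over $0,1,\infty$ lie in $\Lambda$. By 5.2, so do its fibres over $\overline{\mathbf Q}$. Therefore the zeros and poles of
$$u_n=\prod_i(1+p^nb_i)$$
lie in $\Lambda$.

Suppose that $db$ vanishes at a point $a\notin\Lambda$. Choose a closed disc $D\ni a$ which does not meet $\Lambda$. The functions $b_i$ are bounded on $D$, so
$$p^{-n}\,\frac{du_n}{u_n}=\sum_i\frac{db_i}{1+p^nb_i}$$
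converges uniformly on $D$ to $db\ne0$. By Weierstrass preparation, for large $n$ this form is nonzero and has a zero in $D$. This contradicts 4.2 b). ∎

**6.5 Lemma.** *Let $L$ be admissible, let $f\in L$ be nonconstant, and put $\partial=d/df$. There is a $\mathbf Q$-subalgebra $\mathcal B\subset C(X)$, containing $L$ and stable under $\partial$, such that for every nonconstant $b\in\mathcal B$ the zeros and poles of $db$ lie in $\Lambda$.*

*Proof:* Put $L_0=L$ and $L_{n+1}=\partial\,\mathbf Q[L_n]$. Suppose that $L_n$ is admissible and contains $f$. Then $L_{n+1}$ contains $1=\partial f$ and $f=\partial(f^2/2)$. Its nonzero elements have the form $db/df$, so it is admissible by 6.4.

The identity $b=\partial(fb)-f\,\partial b$ shows that $\mathbf Q[L_n]\subset\mathbf Q[L_{n+1}]$. We take for $\mathcal B$ the union of these algebras, and conclude by 6.4. ∎

**6.6** *Proof of Theorem 6.1.* Take $L$ as in 6.3, and $f,\partial,\mathcal B$ as in 6.5. By the primitive element theorem there is $h\in L$ with $C(X)=C(f,h)$. Let
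$$\lambda_1m_1+\dots+\lambda_Nm_N=0,\qquad \lambda_i\in C^\times,\quad\lambda_1=1,$$
be the irreducible equation relating $f$ and $h$. Here the $m_i\in\mathcal B$ are distinct monomials in $f$ and $h$.

Any linear relation among the $m_i$ is given by a polynomial which is divisible by this equation and has no larger degree. It is therefore a scalar multiple of the equation. So $m_2,\dots,m_N$ are linearly independent over $C$, and their Wronskian $w\in\mathcal B$ with respect to $\partial$ is nonzero. Cramer's rule, applied to
$$\sum_{i\ge2}\lambda_i\,\partial^jm_i=-\partial^jm_1\qquad(0\le j\le N-2),$$
gives
$$\lambda_iw\in\mathcal B\quad\text{for all }i.\tag{6.6.1}$$

Multiply $w$ by a high power of $f$, so that it has a pole at a pole of $f$. Then (6.6.1) still holds, and $w$ and $w(f-\lambda)$ are nonconstant for every $\lambda\in C$. Put
$$\psi=\frac{d(wf)}{dw},\qquad\text{so that}\qquad\psi-\lambda=\frac{d\bigl(w(f-\lambda)\bigr)}{dw}.$$
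The right-hand side is nonzero for every $\lambda$, so $\psi$ is nonconstant.

For $\lambda\in\{0,\lambda_1,\dots,\lambda_N\}$ we have $w(f-\lambda)\in\mathcal B$. By 6.5, the zeros and poles of $\psi-\lambda$ lie in $\Lambda$. Thus
$$\psi^{-1}(S)\subset\Lambda\qquad\text{for}\qquad S=\{0,\infty,\lambda_1,\dots,\lambda_N\}.$$
The curve $X$ is defined over $C_S$, so $C_S\supset C_X=C$. Corollary 5.2 now gives $\Lambda=X(C)$. ∎

## 7 The resolvable points

We return to an arbitrary hyperbolic curve $X$.

**7.1** *Proof of Theorem 1.1.* A point of positive genus is a vertex of the stable model, so ii) implies i).

Every finite étale cover of $X$ descends to $X_0$, and stable models commute with base change. Since $\iota$ commutes with finite morphisms, i) implies iii).

To prove that iii) implies ii), we may work on $X_0$ and then apply $\iota$. So we assume $C=C_X$.

*Reduction to the proper case.* If $X$ is not proper, its topological fundamental group is free, hence residually a finite $\ell$-group. There is therefore a Galois cover $X_1\to X$ of $\ell$-power degree with ramification index at least $4$ at every cusp. By the Riemann–Hurwitz formula, $\overline X_1$ has genus at least two.

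If $\overline X_1$ is defined over an algebraically closed subfield, so are its automorphisms, the quotient $\overline X$, and the branch locus $\overline X\setminus X$. Hence $C_{\overline X_1}=C$. It suffices to prove ii) for $\overline X_1$ and a point above $x$. We may therefore assume that $X$ is proper.

*A branched cover.* Choose $t\in C(X)$ with $|t(x)|=1$ whose residue at $x$ is transcendental over the residue field of $C$. Choose $\alpha_1,\alpha_2,\alpha_3\in\mathcal O_C$ with distinct residues. The equation
$$s^\ell=(t-\alpha_1)(t-\alpha_2)(t-\alpha_3)$$
defines an étale torsor over $X^\circ=X\setminus Z$, where $Z$ is a finite set which we may take to have at least two elements. Let $Y^\circ$ be a component of this torsor.

The residue field at a point of $Y^\circ$ above $x$ contains the function field of the reduction of this equation. The latter is a curve of positive genus, because $\ell\ne p$. So all points of $Y^\circ$ above $x$ have positive genus.

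*Removing the branch points.* By 6.1, the points of $Z$ are virtual cusps. Apply 4.1 to an affinoid $U\subset(X^\circ)^{\rm an}$ containing $x$. We obtain a $\Sigma$-cover of $X$ whose points above $x$ map to points of $Y^\circ$ above $x$. They have positive genus, which proves ii).

*The criterion for* (RNS). If $C_X=C$, all points of type 2 satisfy iii). If $C_X\ne C$, choose a closed unit disc in $X_0^{\rm an}$ with coordinate $T$, an element $a\in\mathcal O_C\setminus C_X$, and a radius $r$ smaller than the distance from $a$ to $C_X$. The disc $\{|T-a|\le r\}$ has no centre in $C_X$, so its boundary point does not satisfy iii).

Finally $C_X\supset\mathbf C_p$, so $C_X=C$ whenever $C=\mathbf C_p$. ∎

**7.2** *Proof of Corollary 1.2.* The morphism $\mathcal Y\to\mathcal X$ descends to the ring of integers of $C_X$, whose residue field is algebraically closed. So the nodes of $\mathcal Y$ and their images are rational over that residue field.

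Conversely, suppose that $z$ is rational over it. The residue disc of $z$ then contains a point of type 2 defined over $C_X$. By 1.1, the stable model of some cover has a component contracted to $z$. Its special fibre is connected and surjects onto that of $\mathcal X$. So this component meets another one, and therefore contains a node. ∎

**7.3 Corollary.** *Let $X$ and $X'$ be hyperbolic curves over complete algebraically closed extensions of $\mathbf Q_p$. An isomorphism of their tempered fundamental groups induces a homeomorphism $X_0^{\rm an}\cong (X_0')^{\rm an}$ which preserves the types of points.*

*Proof:* Base change from $X_0$ to $X$ changes neither the finite étale covers nor their skeleta, so it does not change the tempered fundamental group. The curves $X_0$ and $X_0'$ satisfy (RNS) by 1.1. For curves satisfying (RNS), Lepage reconstructs the Berkovich space and the types of its points from the tempered fundamental group [Le2, §4]. ∎

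## 8 Appendix: Kummer classes of cycles

We prove the statement used in 4.4. It is a standard consequence of the relation between the Jacobian of a curve and that of its skeleton; compare [BR]. We include an argument because $e$ may be divisible by $p$.

**8.1 Proposition.** *Let $Y$ be a proper curve, $\Gamma\subset Y^{\rm an}$ the skeleton of a semistable model, $\gamma\in\mathrm H_1(\Gamma,\mathbf Z)$, and $e\ge1$. There is $f\in C(Y)^\times$, with divisor divisible by $e$, such that the slopes of $\log|f|$ along each oriented edge are congruent modulo $e$ to the coefficient of that edge in $\gamma$.*

*Proof:* Consider an oriented edge of length $l$ whose coefficient is congruent to $n$, with $0\le n<e$. Let $F$ be the continuous function on this edge which vanishes at both ends, has slope $n$ on the first $l(e-n)/e$, and has slope $n-e$ on the rest. This defines a function $F$ on $\Gamma$.

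The break points of $F$ have type 2, because $|C^\times|$ is divisible. Since $\gamma$ is a cycle, the sum of the outgoing slopes of $F$ at any point is divisible by $e$.

Refine the model to a semistable model $\mathcal Y$ with smooth components, having the break points among its vertices. Then $F$ defines a vertical Cartier divisor. It is given by a monomial $cx^k$ near a node $xy=\pi$, and by a constant elsewhere. Let $\mathcal L$ be the associated line bundle, normalized so that its canonical section $1$ on the generic fibre satisfies $\log\|1\|=F$ on $\Gamma$.

The degree of $\mathcal L$ on a component is, up to sign, the sum of the outgoing slopes at the corresponding vertex. So it is divisible by $e$. Using sections through smooth points, choose a line bundle $\mathcal H$ such that $\mathcal L\otimes\mathcal H^{-e}$ has degree zero on every component.

This bundle is an $\mathcal O_C$-point of $\mathrm{Pic}^0_{\mathcal Y/\mathcal O_C}$, which is a semi-abelian scheme [BLR, 9.4, Thm. 1]. Multiplication by $e$ on such a scheme is flat, quasi-finite and surjective. As $\mathcal O_C$ is henselian, its fibre over our point has a nonempty finite flat part. As $C$ is algebraically closed, this part has an $\mathcal O_C$-point. Hence $\mathcal L\cong\mathcal M^{\otimes e}$ for some line bundle $\mathcal M$ on $\mathcal Y$.

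Take a nonzero rational section $m$ of $\mathcal M$ and write $1=f\,m^{\otimes e}$. On $Y$ we have $\operatorname{div}f=-e\operatorname{div}m$, and on $\Gamma$ we have
$$\log|f|=F-e\log\|m\|.$$
The function $\log\|m\|$ has integer slopes, so $f$ has the required properties. ∎
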